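\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\DeclareMathOperator{\Div}{div}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Weak anomalous dissipation and Yaglom's law for stationary martingale solutions to the 3D Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Yaglom's $4/3$ law for the temperature in three-dimensional, randomly forced convection, in the limit of vanishing thermal diffusivity. The fluid obeys the Boussinesq equations in a horizontally periodic layer, with ordinary viscosity and full buoyancy coupling. It is driven by a fixed additive noise that is nondegenerate at one horizontal wavevector. The result holds for every stationary martingale solution satisfying the mean energy inequality, and the viscosity may be fixed or may vanish like a small power of the diffusivity. The main step is a proof of weak anomalous dissipation of the temperature variance, the analogue of the hypothesis under which flux laws have been derived for the Navier--Stokes and SQG equations. We show that a state of large variance must be nearly stratified, that its stratification is unstable, and that the nonlinear terms are too weak to counteract the noise along the growing mode.
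\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}

We study a randomly heated fluid in the layer $D=\T^2\times(0,\pi)$, where $\T=\mathbb{R}/2\pi\mathbb{Z}$. Points are written $x=(y,z)$ with $y\in\T^2$. The velocity is $u=(v,w)$, with $w$ its vertical component. Together with the temperature $\theta$, it solves
\begin{equation}\tag{B}\label{B}
\begin{cases}
du+(u\cdot\nabla u+\nabla p)\,dt=(\nu\Delta u+\theta e_3)\,dt+dW^u,\\
d\theta+u\cdot\nabla\theta\,dt=\kappa\Delta\theta\,dt+dW^\theta,\\
\Div u=0\text{ in }D,\qquad \theta=0\text{ on }\partial D.
\end{cases}
\end{equation}
Here $\nu,\kappa\in(0,1]$ are the viscosity and the thermal diffusivity. The walls may be no-slip ($u=0$) or stress-free ($w=0$ and $\partial_zv=0$). In the first case $V$ denotes the space of divergence-free $H^1$ fields vanishing on $\partial D$. In the second it denotes the divergence-free $H^1$ fields with $w|_{\partial D}=0$ and $\int_Dv=0$. The closure of $V$ in $L^2$ is $H$. The $L^2$ norm $\|\cdot\|$ and inner product $\ip{\cdot}{\cdot}$ always refer to normalized Lebesgue measure.

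The forcing is white in time and does not depend on $\nu$ or $\kappa$:
\[
W^u_t=\sum_jg_j\beta_j(t),\qquad W^\theta_t=\sum_j\sigma_j\tilde\beta_j(t).
\]
The $\beta_j,\tilde\beta_j$ are independent Brownian motions, $g_j\in H$, $\sigma_j\in L^2(D)$, and
\[
\ep_u:=\frac12\sum_j\|g_j\|^2\in[0,\infty),\qquad \ep:=\frac12\sum_j\|\sigma_j\|^2\in(0,\infty).
\]
We work with stationary martingale solutions, which are the statistically stationary counterparts of Leray's weak solutions. They are described in Definition \ref{def:sol}, and they exist for all $\nu,\kappa$ (Appendix \ref{app}).

Write $T_rf(x)=f(x+r)$ and $\delta_rf=T_rf-f$. Yaglom \cite{Yag} predicted that in a turbulent flow
\[
\big\langle|\delta_{\ell\hat n}\theta|^2\,\delta_{\ell\hat n}u\cdot\hat n\big\rangle\sim-\tfrac43\ep\ell
\]
for $\ell$ between the diffusive scale and the scale of the forcing, where the brackets denote an average. This says that all the injected temperature variance is carried through these scales towards smaller ones.

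To define increments near the walls, we extend $\theta$, $w$ and $\sigma_j$ oddly in $z$, and $v$ evenly. This gives fields on $\T^3$, on which the temperature equation continues to hold. For stress-free walls the extended pair is a solution of the full Boussinesq system on $\T^3$.

\begin{definition}
The third order structure function of a stationary solution is
\[
S(\ell)=\E\fint_{S^2}\fint_{\T^3}|\delta_{\ell\hat n}\theta|^2\,\delta_{\ell\hat n}u\cdot\hat n\,dx\,dS(\hat n).
\]
\end{definition}

Our assumptions concern only the noise. Given $k\in\mathbb{Z}^2\setminus\{0\}$ and $f\in H^1_0(0,\pi)$, define the divergence-free \emph{roll}
\begin{equation}\label{roll}
\phi_f(y,z)=\Big(-\frac{k}{|k|^2}f'(z)\sin(k\cdot y),\ f(z)\cos(k\cdot y)\Big).
\end{equation}

\begin{assumption}\label{a1}
For some $k\in\mathbb{Z}^2\setminus\{0\}$, one of the following holds.
\begin{itemize}
\item[\textup{(T)}] $W^u=0$, and $\mathcal Q(f):=\sum_j\ip{\sigma_j}{f(z)\cos(k\cdot y)}^2>0$ for all nonzero $f\in H^1_0(0,\pi)$.
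\item[\textup{(M)}] $\mathcal Q(f):=\sum_j\ip{g_j}{\phi_f}^2>0$ for all nonzero $f\in H^1_0(0,\pi)$.
\end{itemize}
\end{assumption}

In case (T) the forcing is purely thermal, and buoyancy alone moves the fluid. In case (M) the fluid is also stirred mechanically, and the thermal noise is arbitrary. Examples are $\sigma_j=c_j\sin(jz)\cos(k\cdot y)$ and $g_j=c_j\phi_{\sin(jz)}$ respectively, with nonzero coefficients $c_j$ that may decay as fast as one likes. The next assumption is needed only to obtain a rate.

\begin{assumption}\label{a2}
There are $c,s>0$ such that the form in Assumption \ref{a1} satisfies $\mathcal Q(f)\ge c\sum_{j\ge1}j^{-s}f_j^2$ for all $f=\sum_{j\ge1} f_j\sin(jz)\in H^1_0(0,\pi)$.
\end{assumption}

Our first result is weak anomalous dissipation of the temperature variance.

\begin{thm}\label{Thm1}
Suppose that Assumption \ref{a1} holds. Let $m(\kappa)$ be the supremum of $\kappa\E\|\theta\|^2$ over all $\nu\in[\kappa^{1/200},1]$ and all stationary martingale solutions of \eqref{B}. Then
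\begin{equation}\tag{WAD}\label{WAD}
\lim_{\kappa\to0}m(\kappa)=0.
\end{equation}
If Assumption \ref{a2} also holds, then $m(\kappa)\le C\kappa^\gamma$ for some $C,\gamma>0$.
\end{thm}

The second result is the flux law.

\begin{thm}\label{Thm2}
Suppose that Assumption \ref{a1} holds. For each $\kappa$, choose any $\nu\in[\kappa^{1/200},1]$ and any stationary martingale solution of \eqref{B}. Then $\ell_\kappa:=m(\kappa)^{1/4}$ tends to zero with $\kappa$, and
\begin{equation}\label{Yaglom}
\lim_{\ell_I\to0}\limsup_{\kappa\to0}\sup_{\ell\in[\ell_\kappa,\ell_I]}\left|\frac{S(\ell)}{\ell}+\frac43\ep\right|=0.
\end{equation}
Under Assumption \ref{a2} we have $\ell_\kappa\le C\kappa^{\gamma/4}$.
\end{thm}

In particular, both theorems apply to the limit $\kappa\to0$ at any fixed $\nu\in(0,1]$. We have not tried to optimize the exponent $1/200$.

\subsection{Discussion and context}

We begin with the class of solutions.

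\begin{definition}\label{def:sol}
A \emph{stationary martingale solution} of \eqref{B} consists of a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$, independent $(\mathcal F_t)$-Brownian motions $\beta_j,\tilde\beta_j$, and a progressively measurable process $(u,\theta)$ with the following properties.
\begin{enumerate}
\item Almost surely, the path is weakly continuous in $H\times L^2(D)$ and lies in $L^2_{loc}([0,\infty);V\times H^1_0(D))$. For all $t\ge0$, $\varphi\in V$ and $\psi\in H^1_0(D)$ it satisfies
\begin{align}
\ip{u_t-u_0}{\varphi}&=\int_0^t\Big(\ip{u\otimes u-\nu\nabla u}{\nabla\varphi}+\ip{\theta}{\varphi_3}\Big)ds+\ip{W^u_t}{\varphi},\label{weaku}\\
\ip{\theta_t-\theta_0}{\psi}&=\int_0^t\ip{\theta u-\kappa\nabla\theta}{\nabla\psi}\,ds+\ip{W^\theta_t}{\psi}.\label{weakth}
\end{align}
\item The law of the path is invariant under time shifts.
\item $\E\|\nabla u\|^2$ and $\E\|\nabla\theta\|^2$ are finite, and the mean energy inequality holds:
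\begin{equation}\label{energy}
\nu\E\|\nabla u\|^2\le\ep_u+\E\ip{w}{\theta}.
\end{equation}
\end{enumerate}
\end{definition}

Weak anomalous dissipation was introduced by Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW}. They showed that the condition $\nu\E\|u\|^2\to0$ implies Kolmogorov's $4/5$ law for the stochastic 3D Navier--Stokes equations. Similar hypotheses give the flux laws of the 2D Navier--Stokes equations \cite{BCPW2} and of the SQG equation \cite{LLW}. As noted in \cite{LLW}, verifying the hypothesis is an open problem in all three settings.

For a \emph{passive} scalar, \eqref{WAD} and Yaglom's law were proved by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP}; see also \cite{BBP2}. This is the closest earlier result. There the velocity is independent of the scalar source and its viscosity is fixed. In three dimensions the Navier--Stokes equations have to be regularized by hyperviscosity or by Galerkin truncation. The proof rests on the positivity of the Lagrangian Lyapunov exponent of this fixed velocity process.

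Theorems \ref{Thm1} and \ref{Thm2} settle the corresponding problem for the \emph{active} scalar in \eqref{B}, without regularizing the Navier--Stokes equations. A constant flux of temperature variance is a basic postulate in the theory of convective turbulence \cite{LF}, and to our knowledge it had not been derived from the Boussinesq equations. The feedback on the velocity cannot be neglected. The variance balance only bounds the buoyancy force by $O(\kappa^{-1/2})$, and in other systems an active scalar is observed to cascade in the direction opposite to a passive one \cite{CCMV}.

Several recent works study related properties of active scalars. Agresti, Cooperman and Flynn \cite{ACF} prove mixing in negative Sobolev norms for a two-dimensional hyperviscous Boussinesq system with small coupling. Galeati, Luongo and Pappalettera \cite{GLP} obtain anomalous dissipation in two dimensions when a rough transport noise is added to the velocity. Hu and Kiselev \cite{HK} use the rigidity of stratified states to show that strong buoyancy enhances dissipation in a container with cold walls. F\"oldes and Park \cite{FP} prove a lower bound on the Nusselt number in stochastically forced Rayleigh--B\'enard convection. Like us, they use a one-dimensional projection and noise acting on infinitely many modes.

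\begin{remark}\label{rmk1}
Some nondegeneracy of the noise is necessary. Suppose that $W^u=0$ and $W^\theta=\sqrt2\sin(z)\tilde\beta_1$. Let $X$ be the stationary solution of $dX=-\kappa X\,dt+d\tilde\beta_1$. Then $u=0$, $\theta=\sqrt2\sin(z)X_t$ is a stationary solution with $\kappa\E\|\theta\|^2=\ep$ and $S\equiv0$. The stability of such conductive states is studied in \cite{FGRW}.
\end{remark}

\begin{remark}
In case (T) the temperature does not stay bounded as $\kappa\to0$. Let $\psi$ be a Dirichlet eigenfunction with $\sum_j\ip{\sigma_j}{\psi}^2>0$. It\^o's formula for $\ip{\theta}{\psi}^2$ gives
\[
\sum_j\ip{\sigma_j}{\psi}^2\le C\,\E\big(\|u\|\|\theta\|^2\big)+C\kappa\E\|\theta\|^2.
\]
By Lemma \ref{lem:vel} below, $\E\|u\|^2\to0$. Theorem \ref{Thm1} then forces $\E\|\theta\|^4\to\infty$.
\end{remark}

We describe the proof of Theorem \ref{Thm1} in case (T) with $\nu=1$, ignoring logarithms. The work done by buoyancy equals the heat flux through the walls, and this gives $\E\|\nabla u\|^2\lesssim\kappa^{1/5}$. If $\theta$ has size $\kappa^{-1/2}$, the pressure must therefore almost balance the buoyancy, so $\theta$ is close to a function of $z$. A nonzero profile vanishing on both walls decreases somewhere. It therefore has a Rayleigh--Taylor mode, with growth rate $\lambda\sim\kappa^{-1/4}$.

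The amplitude of this mode satisfies $dY=(\lambda Y+R)\,dt+d\Xi$, where $\Xi$ is a Brownian motion. In a stationary state $Y$ cannot grow exponentially, so the remainder $R$ would have to cancel the noise. Over a time $1/\lambda$ the noise contributes $\kappa^{10/80}$, while we show that $R$ contributes at most $\kappa^{11/80}$. Since only sizes are compared, the argument needs neither uniqueness nor a Markov property. This is why it applies to weak solutions.

That noise expels a system from an unstable equilibrium is a classical principle \cite{Kif}. Our bound on the heat flux follows the background method of Doering and Constantin \cite{DC}, and the growing mode is found variationally, in the spirit of \cite{Cha,GT}. The passage from \eqref{WAD} to \eqref{Yaglom} is the K\'arm\'an--Howarth--Monin argument of \cite{BCPW,BBP}. We include proofs of these steps.

Two limitations should be noted. The Prandtl number $\nu/\kappa$ tends to infinity in our results, and we do not treat the case in which it is fixed. Also, $S$ is an average over the whole domain, so Theorem \ref{Thm2} does not say how the flux is divided between the bulk and the neighborhood of the walls.

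\section{Preliminary results}

Constants $C,c>0$ may change from line to line and depend only on the noise coefficients and on $k$. A parameter $M\ge2$ will appear, and we absorb multiplicative constants into powers $M^C$. A bar denotes the average in $y$. We let $\|\cdot\|_{-1}$ be the norm dual to $\|\nabla\cdot\|$ on $H^1_0(D)$. Horizontal averaging is a contraction for $\|\cdot\|_{-1}$, $\|\cdot\|$ and $\|\nabla\cdot\|$.

For $\psi\in H^1_0(D)$ and $\delta\in(0,1]$ we have
\begin{equation}\label{poinc}
\|\psi\|_{-1}\le\|\psi\|\le\|\nabla\psi\|,\qquad \|\psi\|^2\le\|\psi\|_{-1}\|\nabla\psi\|,\qquad \|\mathbf 1_{\{\operatorname{dist}(x,\partial D)<\delta\}}\psi\|\le\delta\|\nabla\psi\|.
\end{equation}
We fix cutoffs $\chi_\delta(z)\in[0,1]$ that vanish near the walls, equal $1$ at distance at least $\delta$ from them, and satisfy $|\chi_\delta^{(j)}|\le C\delta^{-j}$ for $j=1,2$.

The first two lemmas are a priori estimates for stationary martingale solutions.

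\begin{lemma}\label{lem:var}
We have $\kappa\E\|\nabla\theta\|^2=\ep$ and $\kappa^2\E\|\theta\|^4\le3\ep^2$. All moments of $\|\theta\|$ are finite.
\end{lemma}

\begin{proof}
We work on $\T^3$. Let $b\in C^2(\mathbb R)$ have bounded first and second derivatives, with $b(0)=b'(0)=0$. Mollify the temperature equation in space, apply It\^o's formula to the integral of $b$ of the mollified temperature, and remove the mollification. Almost surely $u\cdot\nabla\theta$ is locally integrable in space and time, so the transport term converges to $\int_0^t\ip{b'(\theta)}{u\cdot\nabla\theta}\,ds$. This vanishes because $b'(\theta)\nabla\theta=\nabla b(\theta)$. The other time integrals converge almost surely and the stochastic integral converges in probability. Thus
\[
d\fint b(\theta)=\Big\langle b''(\theta),\frac12\sum_j\sigma_j^2-\kappa|\nabla\theta|^2\Big\rangle dt+\sum_j\ip{b'(\theta)}{\sigma_j}\,d\tilde\beta_j.
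\]
Letting $0\le b''\uparrow2$, we find that $X=\|\theta\|^2$ satisfies
\[
dX=(2\ep-2\kappa\|\nabla\theta\|^2)\,dt+2\sum_j\ip{\theta}{\sigma_j}\,d\tilde\beta_j.
\]
Taking expectations proves the first claim, and so $\kappa\E X\le\ep$.

For integers $p,n\ge1$, apply It\^o's formula to $G(X)$, where $G'(X)=n^p(1-e^{-X/n})^p$. The function $G'$ is bounded, $G'\le X^p$ and $0\le G''\le pX^{p-1}$. Since $\sum_j\ip{\theta}{\sigma_j}^2\le2\ep X$, stationarity and \eqref{poinc} give $\kappa\E[XG'(X)]\le(2p+1)\ep\,\E X^p$. Letting $n\to\infty$ yields $\kappa\E X^{p+1}\le(2p+1)\ep\,\E X^p$, and the remaining claims follow by induction.
\end{proof}

\begin{lemma}\label{lem:vel}
We have $\nu\E\|\nabla u\|^2\le2\ep_u+C(\kappa/\nu)^{1/5}$.
\end{lemma}

\begin{proof}
Take $\psi=z-\pi\min(z/\delta,1)$ in \eqref{weakth} and use stationarity. As $\partial_z\theta$ has zero mean,
\[
\E\ip{w}{\theta}=\frac\pi\delta\,\E\ip{w\theta-\kappa\partial_z\theta}{\mathbf 1_{\{z<\delta\}}}.
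\]
Both $w$ and $\theta$ vanish on the walls. By \eqref{poinc} and Lemma \ref{lem:var},
\begin{align*}
\E\ip{w}{\theta}&\le C\delta\,\E\big(\|\nabla u\|\|\nabla\theta\|\big)+C\kappa\delta^{-1/2}\E\|\nabla\theta\|\\
&\le\frac\nu2\E\|\nabla u\|^2+\frac{C\delta^2}{\nu\kappa}+C\Big(\frac\kappa\delta\Big)^{1/2}.
\end{align*}
Choose $\delta=\nu^{2/5}\kappa^{3/5}$ and insert the result in \eqref{energy}.
\end{proof}

The next two lemmas are deterministic. The first says that a temperature in approximate hydrostatic balance is approximately stratified.

\begin{lemma}\label{lem:hydro}
Let $\vartheta\in H^1_0(D)$ and $a,b\ge0$. Suppose that $|\ip{\vartheta}{\varphi_3}|\le a\|\varphi\|+b\|\nabla\varphi\|$ for all $\varphi\in V$. Then
\[
\|\vartheta-\bar\vartheta\|_{-1}\le C\big(a+b^{2/3}\|\nabla\vartheta\|^{1/3}\big).
\]
\end{lemma}

\begin{proof}
Set $X=\|\vartheta-\bar\vartheta\|_{-1}$ and $Z=\|\nabla(\vartheta-\bar\vartheta)\|$, so that $X\le Z\le\|\nabla\vartheta\|$. We may assume $X>0$. Let $\psi\in H^1_0(D)$ solve $-\Delta\psi=\vartheta-\bar\vartheta$. Then $\bar\psi=0$ and
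\[
\ip{\vartheta-\bar\vartheta}{\psi}=X^2,\qquad\|\nabla\psi\|=X,\qquad\|\nabla^2\psi\|=\|\vartheta-\bar\vartheta\|\le\sqrt{XZ}.
\]
Put $\delta=\sqrt{X/(2Z)}$ and $\Psi=\chi_\delta\psi$. By \eqref{poinc},
\[
\|\nabla\Psi\|\le CX,\qquad\|\nabla^2\Psi\|\le\sqrt{XZ}+CX/\delta\le C\sqrt{XZ}.
\]
Since $\bar\Psi=0$, the same inequalities give
\[
\ip{\vartheta}{\Psi}=\ip{\vartheta-\bar\vartheta}{\Psi}\ge X^2-\delta^2XZ=X^2/2.
\]
The field $\varphi=(-\nabla_y\Delta_y^{-1}\partial_z\Psi,\Psi)$ is divergence-free, has zero mean and vanishes near the walls, so it lies in $V$. It satisfies $\|\varphi\|\le CX$ and $\|\nabla\varphi\|\le C\sqrt{XZ}$. The hypothesis now gives $X^2\le C(aX+b\sqrt{XZ})$, which implies the claim.
\end{proof}

We will need a growing mode for each profile in the set
\[
\mathcal K_M=\{h\in H^1_0(0,\pi):\ \|h\|\ge1/M,\ \|h'\|\le M\},\qquad M\ge2.
\]
This set is weakly compact in $H^1_0$ and compact in $L^2$. The exponent $1/4$ in the next lemma reflects a viscous boundary layer of width $\mu^{1/2}$. The exponent $1/2$ given by a direct energy estimate would not suffice in Section \ref{sec:wad}.

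\begin{lemma}\label{lem:mode}
There is a constant $C_0\ge1$ with the following property. Let $M\ge2$, $h\in\mathcal K_M$ and $\mu\in(0,1]$. Then there are $\omega>0$ and a roll $\phi=\phi_f\in V$ with $\|\phi\|=1$ such that
\begin{equation}\label{eigen}
\omega^2\ip{\phi}{\varphi}+\omega\mu\ip{\nabla\phi}{\nabla\varphi}=-\ip{h'\phi_3}{\varphi_3}\qquad\text{for all }\varphi\in V,
\end{equation}
and
\begin{equation}\label{modebounds}
M^{-C_0}\le\omega\le M^{C_0},\qquad f\in\mathcal K_{M^{C_0}},\qquad\|f\|_{H^2}\le M^{C_0}\mu^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal X=H^2_0(0,\pi)$ for no-slip walls and $\mathcal X=H^2\cap H^1_0(0,\pi)$ for stress-free walls. Then $\phi_\zeta\in V$ exactly when $\zeta\in\mathcal X$. The norms $\|\phi_\zeta\|$ and $\|\nabla\phi_\zeta\|$ are equivalent to $\|\zeta\|_{H^1}$ and $\|\zeta\|_{H^2}$ respectively. Define
\[
\mathcal B(\zeta)=-\ip{h'(\phi_\zeta)_3}{(\phi_\zeta)_3}=\frac1{2\pi}\int_0^\pi h\,(\zeta^2)'\,dz,
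\]
and note that
\begin{equation}\label{Bbound}
|\mathcal B(\zeta)|\le\|h'\|\|\zeta\|\|\zeta\|_{L^\infty}\le CM\|\zeta\|\|\phi_\zeta\|.
\end{equation}
When $\mathcal B(\zeta)>0$, let $\omega(\zeta)$ be the positive root $x$ of $x^2\|\phi_\zeta\|^2+x\mu\|\nabla\phi_\zeta\|^2=\mathcal B(\zeta)$. Let $\omega$ be the supremum of $\omega(\zeta)$ over all such $\zeta\in\mathcal X$.

\emph{Step 1: the size of $\omega$.} Set $d=1/(16\pi M^4)$. On an interval of length $d$, the oscillation of $h$ is at most $M\sqrt{\pi d}=1/(4M)$. Choose $z_0$ with $|h(z_0)|\ge1/M$. Its distance from both endpoints is at least $16d$.

If $h(z_0)>0$, let $\zeta$ increase smoothly from $0$ to $1$ on $[z_0,z_0+d]$ and decrease back to $0$ on $[\pi-d,\pi]$. If $h(z_0)<0$, let it increase on $[0,d]$ and decrease on $[z_0-d,z_0]$. Let $\zeta$ be constant on the remaining intervals. In both cases $\zeta\in H^2_0$ and
\[
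\int_0^\pi h\,(\zeta^2)'\,dz\ge\frac3{4M}-\frac1{4M}.
\]
We can arrange that $\|\zeta\|_{H^2}\le M^C$. Since $\mu\le1$, it follows that $\omega\ge\omega(\zeta)\ge M^{-C}$. By \eqref{Bbound} we also have $\omega^2\le CM$.

\emph{Step 2: existence of the mode.} By the definition of $\omega$, the quadratic form
\[
\zeta\mapsto\omega^2\|\phi_\zeta\|^2+\omega\mu\|\nabla\phi_\zeta\|^2-\mathcal B(\zeta)
\]
is nonnegative on $\mathcal X$. A maximizing sequence for $\omega(\cdot)$, normalized by $\|\phi_\zeta\|=1$, is bounded in $H^2$ by \eqref{Bbound}. A subsequence converges weakly in $H^2$ and strongly in $H^1$ to some $f\in\mathcal X$ with $\|\phi_f\|=1$. By lower semicontinuity the form vanishes at $f$. Its first variation there is \eqref{eigen} for $\varphi=\phi_\zeta$, $\zeta\in\mathcal X$.

For general $\varphi\in V$, put $\zeta=2\,\overline{\varphi_3\cos(k\cdot y)}$. Incompressibility gives
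\[
\zeta'=-2\,\overline{(k_1\varphi_1+k_2\varphi_2)\sin(k\cdot y)}.
\]
Hence $\zeta\in\mathcal X$. At each height, $\phi_\zeta$ is the orthogonal projection of $\varphi$ onto the span of $(k\sin(k\cdot y),0)$ and $(0,\cos(k\cdot y))$. No term of \eqref{eigen} changes when $\varphi$ is replaced by $\phi_\zeta$, so \eqref{eigen} holds on all of $V$.

The normalization gives $\|f\|_{H^1}\le C$, and \eqref{Bbound} gives $\omega^2\le\mathcal B(f)\le CM\|f\|$. Thus $f\in\mathcal K_{M^C}$.

\emph{Step 3: the $H^2$ bound.} Let $f_*\in H^2\cap H^1_0$ solve $f_*-|k|^{-2}f_*''=-\omega^{-2}h'f$. Then $\|f_*\|_{H^2}\le M^C$, and \eqref{eigen} becomes
\[
\ip{\phi_f-\phi_{f_*}}{\phi_\zeta}+\frac\mu\omega\ip{\nabla\phi_f}{\nabla\phi_\zeta}=0\qquad\text{for all }\zeta\in\mathcal X.
\]
So $f$ minimizes $\|\phi_\zeta-\phi_{f_*}\|^2+(\mu/\omega)\|\nabla\phi_\zeta\|^2$ over $\zeta\in\mathcal X$. We compare it with $\zeta=\chi_\delta f_*$. Since $f_*$ vanishes at the endpoints and $\|f_*'\|_{L^\infty}\le M^C$,
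\[
\|\zeta-f_*\|_{H^1}^2\le M^C\delta,\qquad\|\zeta\|_{H^2}^2\le M^C/\delta.
\]
Therefore $\mu\|f\|_{H^2}^2\le M^C(\delta+\mu/\delta)$. Taking $\delta=\mu^{1/2}$ completes the proof.
\end{proof}

The last lemma is the K\'arm\'an--Howarth--Monin (KHM) relation for the temperature. For $r\in\mathbb R^3$, set
\[
F(r)=\E\fint_{\T^3}|\delta_r\theta|^2\delta_ru\,dx,\qquad\Gamma(r)=\E\ip{\theta}{T_r\theta},\qquad A(r)=\frac12\sum_j\ip{\sigma_j}{T_r\sigma_j},
\]
where the inner products are taken on $\T^3$.

\begin{lemma}[KHM relation]\label{lem:KHM}
For a stationary martingale solution, $F$, $A$ and $\nabla\Gamma$ are continuous. Every even $\eta\in C_c^\infty(\mathbb R^3)$ satisfies
\begin{equation}\label{KHM}
\int\nabla\eta\cdot(F+4\kappa\nabla\Gamma)\,dr=4\int\eta A\,dr.
\end{equation}
\end{lemma}

\begin{proof}
By interpolation, the Sobolev inequality and Lemma \ref{lem:var},
\[
\E\big(\|u\|_{L^6}\|\theta\|_{L^{12/5}}^2\big)\le C(\E\|\nabla u\|^2)^{1/2}(\E\|\theta\|^6)^{1/4}(\E\|\nabla\theta\|^2)^{1/4}<\infty.
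\]
Thus all cubic expressions below are integrable. We have $\nabla\Gamma(r)=\E\fint\theta\,T_r\nabla\theta\,dx$, and the continuity statements follow by dominated convergence.

Let $K\theta=\int\eta(r)T_r\theta\,dr$. The operator $K$ is symmetric and smoothing, and $\theta$ is a continuous semimartingale in $H^{-1}(\T^3)$. It\^o's formula for $\ip{\theta}{K\theta}$ and stationarity give
\[
0=\E\ip{\theta u-\kappa\nabla\theta}{\nabla K\theta}+\int\eta A\,dr.
\]
With $J(r)=\E\fint u\,\theta\,T_r\theta\,dx$, this reads
\begin{equation}\label{preKHM}
\int\nabla\eta\cdot(J+\kappa\nabla\Gamma)\,dr=\int\eta A\,dr.
\end{equation}
Expanding the increments gives
\[
F(r)=2J(r)-2J(-r)+\E\fint\theta^2\,(T_ru-T_{-r}u)\,dx.
\]
The last term is divergence-free in $r$, and $\nabla\eta$ is odd. Hence $\int\nabla\eta\cdot F=4\int\nabla\eta\cdot J$, and \eqref{KHM} follows from \eqref{preKHM}.
\end{proof}

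\section{Proof of Weak Anomalous Dissipation}\label{sec:wad}

Throughout this section Assumption \ref{a1} holds, $\nu\in[\kappa^{1/200},1]$, and $(u,\theta)$ is a stationary martingale solution. Set
\[
N=\kappa^{-1/4},\qquad U^2=\begin{cases}\kappa^{1/5}\nu^{-6/5}&\text{in case (T)},\\ \nu^{-1}&\text{in case (M)}.\end{cases}
\]
In both cases $\kappa^{1/10}\le U\le\kappa^{-1/400}$. In particular $N^{-1}\le U\le N$. Lemmas \ref{lem:var} and \ref{lem:vel} give
\begin{equation}\label{sizes}
\E\|\nabla u\|^2\le CU^2,\qquad\E\|\nabla\theta\|^2\le CN^4.
\end{equation}

We measure the nondegeneracy of the noise by the nonincreasing function
\[
q(M)=\inf_{f\in\mathcal K_M}\mathcal Q(f),\qquad M\ge2.
\]
Since the noise coefficients are square summable, $\mathcal Q$ is sequentially weakly continuous on $H^1_0(0,\pi)$. The infimum is therefore attained, and $q(M)>0$ by Assumption \ref{a1}.

\begin{prop}\label{prop}
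There is a constant $C$ such that, for all $M\ge2$,
\begin{equation}\label{tail}
\PP\Big(\|\theta_0\|>\frac{2N^2}{M}\Big)\le\frac{C}{M^2}+\frac{M^C\kappa^{1/200}}{\sqrt{q(M^C)}}.
\end{equation}
\end{prop}

\begin{proof}
Let $c_0>0$ be a small constant, to be fixed below. If $M>\kappa^{-c_0}$, the right side of \eqref{tail} exceeds $1$ once $C$ is large enough. We may therefore assume that
\begin{equation}\label{small}
2\le M\le\kappa^{-c_0}.
\end{equation}
This also forces $\kappa\le2^{-1/c_0}$. With $C_0$ from Lemma \ref{lem:mode}, define
\[
L=M^{C_0}\log(1/\kappa),\qquad\tau=L/N.
\]
For small $c_0$ we have $\log(1/\kappa)\ge1$ and $\tau\le1$.

Let $\mathcal G$ be the event on which all of the following hold:
\begin{gather*}
\|u_0\|^2+\|u_\tau\|^2+\frac1\tau\int_0^\tau\|\nabla u\|^2dt\le M^2U^2,\\
\|\nabla\theta_0\|^2+\|\theta_\tau\|^2+\frac1\tau\int_0^\tau\|\nabla\theta\|^2dt\le M^2N^4,\\
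\sup_{t\le\tau}\|W^\theta_t\|\le M,\qquad\|W^u_\tau\|\le MU.
\end{gather*}
Recall that $W^u=0$ in case (T) and that $U\ge1$ in case (M). Stationarity, \eqref{sizes}, and the inequalities of Markov and Doob give
\begin{equation}\label{good}
\PP(\mathcal G^c)\le C/M^2.
\end{equation}

\emph{Step 1: the temperature stays close to its initial horizontal average.} In this step we work on $\mathcal G$. We have $\|\theta u\|\le\|\theta\|_{L^4}\|u\|_{L^4}\le C\|\nabla\theta\|\|\nabla u\|$. Hence \eqref{weakth} gives, for $s,t\in[0,\tau]$,
\begin{equation}\label{incr}
\|\theta_t-\theta_s\|_{-1}\le CM^2\tau N^2U+M\tau\kappa N^2+2M\le CM^2LNU.
\end{equation}
Let $\vartheta=\tau^{-1}\int_0^\tau\theta\,dt$, so that $\|\nabla\vartheta\|\le MN^2$. By \eqref{weaku} at time $\tau$,
\[
|\ip{\vartheta}{\varphi_3}|\le\frac{3MU}{\tau}\|\varphi\|+CM^2(U+U^2)\|\nabla\varphi\|\qquad\text{for all }\varphi\in V.
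\]
Since $1/\tau\le N$ and $N^{-1}\le U\le N$, Lemma \ref{lem:hydro} yields
\[
\|\vartheta-\bar\vartheta\|_{-1}\le CM^2\big(NU+(U+U^2)^{2/3}N^{2/3}\big)\le CM^2NU.
\]
Write $\theta_t-\bar\theta_0=(\theta_t-\vartheta)+(\vartheta-\bar\vartheta)+(\bar\vartheta-\bar\theta_0)$ and apply \eqref{incr} to the first and last terms. We obtain
\begin{equation}\label{strat}
\sup_{t\le\tau}\|\theta_t-\bar\theta_0\|_{-1}\le CM^2LNU.
\end{equation}

By \eqref{poinc}, it follows that $\|\theta_0-\bar\theta_0\|^2\le CM^3LN^3U$. Since $U/N\le\kappa^{1/5}$, this is at most $N^4/M^2$ under \eqref{small}, provided that $c_0$ is small enough. We now fix $c_0$. As $\|\bar\theta_0'\|\le MN^2$ on $\mathcal G$, we conclude that
\begin{equation}\label{incl}
\mathcal G\cap\{\|\theta_0\|>2N^2/M\}\subset\mathcal A:=\{N^{-2}\bar\theta_0\in\mathcal K_M\}.
\end{equation}
It remains to bound $\PP(\mathcal A\cap\mathcal G)$.

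\emph{Step 2: the amplitude of the growing mode.} Since $\mathcal K_M$ is compact in $L^2$, we can partition $\mathcal A$ into finitely many events $\mathcal A_i\in\mathcal F_0$ and choose deterministic profiles $h_i\in\mathcal K_M$ such that
\[
\|\bar\theta_0-N^2h_i\|\le1\quad\text{on }\mathcal A_i.
\]
The number of these events will not enter the estimates. Fix $i$ and write $h=h_i$. By \eqref{strat},
\begin{equation}\label{strat2}
\sup_{t\le\tau}\|\theta_t-N^2h\|_{-1}\le CM^2LNU\quad\text{on }\mathcal A_i\cap\mathcal G.
\end{equation}

Apply Lemma \ref{lem:mode} with $\mu=\nu/N$ to obtain $\omega$ and $\phi=\phi_f$. Set
\[
\lambda=N\omega,\qquad Y_t=\lambda\ip{u_t}{\phi}+\ip{\theta_t}{\phi_3}.
\]
For almost every $t$ we have $u_t\in V$. Integration by parts and \eqref{eigen} with $\varphi=u_t$ then give
\[
\ip{N^2hu}{\nabla\phi_3}=-N^2\ip{h'\phi_3}{w}=\lambda^2\ip{u}{\phi}+\lambda\nu\ip{\nabla u}{\nabla\phi}.
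\]
Combining this identity with \eqref{weaku} and \eqref{weakth}, we find
\begin{equation}\label{Yeq}
dY=(\lambda Y+R)\,dt+d\Xi,
\end{equation}
where $\Xi_t=\lambda\ip{W^u_t}{\phi}+\ip{W^\theta_t}{\phi_3}$ and
\[
R=\lambda\ip{u\otimes u}{\nabla\phi}+\ip{\theta-N^2h}{u\cdot\nabla\phi_3}-\kappa\ip{\nabla\theta}{\nabla\phi_3}.
\]

\emph{Step 3: the remainder.} We have
\[
u\cdot\nabla\phi_3=wf'\cos(k\cdot y)-(k\cdot v)f\sin(k\cdot y).
\]
One-dimensional Sobolev embedding gives $\|f\|_{W^{1,\infty}}\le C\|f\|_{H^2}$ and
\[
\|wf''\|\le\|f''\|\sup_z\|w(\cdot,z)\|_{L^2(\T^2)}\le C\|f''\|\|\partial_zw\|.
\]
Since $w$ and $f$ vanish on the walls, it follows that
\[
u\cdot\nabla\phi_3\in H^1_0(D),\qquad\|\nabla(u\cdot\nabla\phi_3)\|\le C\|f\|_{H^2}\|\nabla u\|.
\]
We also have $\|\nabla\phi\|\le C\|f\|_{H^2}$ and $\|\nabla\phi_3\|\le C\|\phi\|=C$. Consequently
\[
|R|\le C\|f\|_{H^2}\Big(\lambda\|\nabla u\|^2+\|\theta-N^2h\|_{-1}\|\nabla u\|\Big)+C\kappa\|\nabla\theta\|.
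\]
We integrate this on $\mathcal A_i\cap\mathcal G$, using \eqref{modebounds}, \eqref{strat2} and $N\tau=L$. The last term contributes at most $CM\kappa^{1/2}\le CMU^2$, so
\begin{equation}\label{Rbound}
\int_0^\tau|R|\,dt\le M^CL^2U^2(N/\nu)^{1/4}.
\end{equation}
Moreover $\lambda\tau=\omega L\ge\log(1/\kappa)$. On $\mathcal G$ we therefore have
\begin{equation}\label{Yend}
e^{-\lambda\tau}|Y_\tau|\le\kappa M^C(NU+N^2)\le M^CU^2.
\end{equation}

\emph{Step 4: comparison with the noise.} The integrated form of \eqref{Yeq} is
\[
Y_0+\xi=e^{-\lambda\tau}Y_\tau-\int_0^\tau e^{-\lambda t}R\,dt,\qquad\xi:=\int_0^\tau e^{-\lambda t}\,d\Xi_t.
\]
By \eqref{Rbound} and \eqref{Yend},
\[
|Y_0+\xi|\le\rho:=M^CL^2U^2(N/\nu)^{1/4}\quad\text{on }\mathcal A_i\cap\mathcal G.
\]
The quantities $\lambda$ and $\phi$ are deterministic. Thus $\xi$ is a centered Gaussian variable independent of $\mathcal F_0$, with
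\[
\operatorname{Var}\xi=\frac{1-e^{-2\lambda\tau}}{2\lambda}\Big(\lambda^2\sum_j\ip{g_j}{\phi}^2+\sum_j\ip{\sigma_j}{\phi_3}^2\Big).
\]
Write $q=q(M^{C_0})$. By \eqref{modebounds} and $\lambda\tau\ge1$, this variance is at least $M^{-C}q/N$ in case (T) and at least $M^{-C}qN$ in case (M).

Both $Y_0$ and $\mathcal A_i$ are $\mathcal F_0$-measurable. Conditioning on $\mathcal F_0$ and bounding the Gaussian density by its maximum gives
\[
\PP(\mathcal A_i\cap\mathcal G)\le\PP\big(\mathcal A_i\cap\{|Y_0+\xi|\le\rho\}\big)\le\frac{\rho\,\PP(\mathcal A_i)}{\sqrt{\operatorname{Var}\xi}}\le\frac{M^CL^2\Lambda}{\sqrt q}\,\PP(\mathcal A_i),
\]
where
\[
\Lambda=\begin{cases}
U^2N^{3/4}\nu^{-1/4}=\kappa^{1/80}\nu^{-29/20}\le\kappa^{21/4000}&\text{in case (T)},\\[2pt]
U^2N^{-1/4}\nu^{-1/4}=\kappa^{1/16}\nu^{-5/4}\le\kappa^{9/160}&\text{in case (M)}.
\end{cases}
\]
Both exponents exceed $1/200$, so $L^2\Lambda\le M^C\kappa^{1/200}$. Summing over $i$ and using \eqref{good} and \eqref{incl} proves \eqref{tail}.
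\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Split $\kappa\E\|\theta_0\|^2$ according to whether $\|\theta_0\|>2N^2/M$, and recall that $\kappa N^4=1$. The Cauchy--Schwarz inequality, Lemma \ref{lem:var} and Proposition \ref{prop} give, for every $M\ge2$,
\begin{equation}\label{final}
m(\kappa)\le\frac4{M^2}+\sqrt3\,\ep\left(\frac C{M^2}+\frac{M^C\kappa^{1/200}}{\sqrt{q(M^C)}}\right)^{1/2}.
\end{equation}
Letting $\kappa\to0$ and then $M\to\infty$ proves \eqref{WAD}.

Now suppose that Assumption \ref{a2} holds. For $f\in\mathcal K_M$, the modes $j>2M^2$ contribute at most $1/(4M^2)$ to $\|f\|^2$. The remaining modes therefore contribute at least $3/(4M^2)$, and so $q(M)\ge cM^{-2-2s}$. Taking $M=2\kappa^{-a}$ in \eqref{final}, with $a>0$ small enough, gives $m(\kappa)\le C\kappa^\gamma$.
\end{proof}

\section{Proof of Yaglom's Law}

\begin{proof}[Proof of Theorem \ref{Thm2}]
In Lemma \ref{lem:KHM}, let $\eta$ run through radial cutoffs approximating the indicator function of the ball $B_\ell$. Since $F$, $\nabla\Gamma$ and $A$ are continuous, we obtain for every $\ell>0$
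\begin{equation}\label{ball}
\frac{S(\ell)}{\ell}=-\frac43\fint_{B_\ell}A(r)\,dr-\frac{4\kappa}{\ell}\fint_{S^2}\hat n\cdot\nabla\Gamma(\ell\hat n)\,dS(\hat n).
\end{equation}
By Lemma \ref{lem:var} and the definition of $m(\kappa)$,
\[
\kappa|\nabla\Gamma|\le(\kappa\E\|\theta\|^2)^{1/2}(\kappa\E\|\nabla\theta\|^2)^{1/2}\le\sqrt{\ep\,m(\kappa)}.
\]
Since $A(0)=\ep$ and $\ell_\kappa=m(\kappa)^{1/4}$, it follows from \eqref{ball} that
\[
\sup_{\ell\in[\ell_\kappa,\ell_I]}\left|\frac{S(\ell)}\ell+\frac43\ep\right|\le\frac43\sup_{|r|\le\ell_I}|A(r)-A(0)|+4\sqrt\ep\,m(\kappa)^{1/4}.
\]
The second term vanishes as $\kappa\to0$ by Theorem \ref{Thm1}. The first does not depend on $\kappa$ and vanishes as $\ell_I\to0$. This proves \eqref{Yaglom}. The statements about $\ell_\kappa$ follow directly from Theorem \ref{Thm1}.
\end{proof}

\appendix
\section{Existence of stationary martingale solutions}\label{app}

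Solutions in the sense of Definition \ref{def:sol} are provided by the Galerkin construction of Flandoli and G\k{a}tarek \cite{FG}. We indicate why the buoyancy term does not affect it and why the limit satisfies \eqref{energy}. Here $\nu$ and $\kappa$ are fixed, and constants may depend on them.

Project \eqref{B} onto the first $n$ eigenfunctions of the Stokes operator and of the Dirichlet Laplacian, and set
\[
\mathcal E=\|u^n\|^2+(\nu\kappa)^{-1}\|\theta^n\|^2.
\]
The transport terms conserve $\mathcal E$, and $2|\ip{w^n}{\theta^n}|\le\nu\|\nabla u^n\|^2+\nu^{-1}\|\nabla\theta^n\|^2$. It\^o's formula therefore gives
\[
d\mathcal E+\big(\nu\|\nabla u^n\|^2+\nu^{-1}\|\nabla\theta^n\|^2\big)dt\le C\,dt+d\mathcal M,
\]
where $\mathcal M$ is a local martingale with $d\langle\mathcal M\rangle\le C\mathcal E\,dt$. This is the same coercive estimate as for the Navier--Stokes equations. The Krylov--Bogoliubov argument yields stationary Galerkin solutions for which
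\[
\E\sup_{t\le T}\mathcal E_t^2+\E\|\nabla u^n\|^2+\E\|\nabla\theta^n\|^2\le C_T
\]
uniformly in $n$. It\^o's formula for $\|u^n\|^2$ shows that they satisfy \eqref{energy}.

The term $u\cdot\nabla\theta$ obeys the same estimates as $u\cdot\nabla u$. The compactness argument of \cite{FG} thus applies to the pair $(u^n,\theta^n)$. Along a subsequence and on a new probability space, it gives almost sure convergence in $L^2_{loc}([0,\infty);H\times L^2(D))$ to a process with the first two properties in Definition \ref{def:sol}. The equations extend to all test functions in $V\times H^1_0$ by density, since $u\otimes u$ and $\theta u$ lie in $L^1_{loc}([0,\infty);L^2)$.

The mean dissipations are lower semicontinuous under this convergence. The bound on $\E\sup_{t\le1}\mathcal E_t^2$ gives uniform integrability, so
\[
\E\int_0^1\ip{w^n}{\theta^n}\,dt\to\E\int_0^1\ip{w}{\theta}\,dt.
\]
Together with stationarity, this proves the third property.

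\end{document}
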